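# The Navier–Stokes equations as a model of computation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the incompressible Navier–Stokes equations on the flat torus, in dimension two or three, simulate a universal Turing machine with polynomial slowdown under one time-independent force with finitely many Fourier modes. The input is written in the initial velocity, with a tolerance that depends only on its length. The output is read from coarse measurements of the velocity, and the fluid converges to a given stable steady state exactly when the machine halts. We also determine the power of this model: in polynomial time it decides exactly the languages in P/poly.

## 1. Introduction

Moore [15] asked whether hydrodynamics can perform computations, and Tao [21] proposed programming the evolution of a fluid as a way to understand its equations. González-Prieto, Miranda and Peralta-Salas [11] showed that every partial recursive function is computed in one pass through a flow on a bordism, obtained by thickening the state graph of a Turing machine. Their vector field is designed freely. Their work raises two further questions: whether a physical system can compute in this way, and whether it could be faster than a Turing machine.

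In this work we answer both questions for the Navier–Stokes equations

$$\partial_tu+u\cdot\nabla u+\nabla P=\nu\Delta u+f,\qquad \operatorname{div}u=0, \tag{1}$$

on the flat torus $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, $d\in\{2,3\}$, with $f$ independent of time. The phase space $H$ consists of the divergence-free fields of zero mean in the Sobolev space $H^2$. A *trigonometric polynomial* will be an element of $H$ with finitely many Fourier modes.

### Related work

Many constructions compute with particle paths in a steady flow. This was done for the Euler equations with an adapted metric in [6], and for Beltrami fields of infinite energy in $\mathbb R^3$ in [5]. Steady Navier–Stokes flows with a deformed metric were treated in [8], which leaves the time-dependent case open. The preprints [16] work on the flat torus. They compile each machine and input into a force, so that a marked particle detects halting. The evolution of the velocity itself was shown to be Turing complete in [4], for the Euler equations on a specially constructed manifold of high dimension.

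One of our tools is the realization of vector fields on invariant manifolds. This method was developed by Poláčik [17], and applied to convection models by Vakulenko [22, 23] through quadratic systems with fast variables. Chaos for (1) with a steady force was recently established in [24]. Approximate realization does not suffice for computation, because an error of fixed size limits the usable memory. We need a version with parameters and a smooth asymptotic phase, and we prove it in full.

Heteroclinic networks were used as finite automata in [1]. Our encoding of words and the role of P/poly come from Siegelmann and Sontag [19]. See [2] for polynomial time in polynomial differential equations, and [3] for advice in ideal fluids.

### Main result

For a binary word $w=w_1w_2\cdots$ put $[w]=\sum_j(2w_j+1)4^{-j}$. Given disjoint labelled balls, the *itinerary* of a solution is the list of labels of the balls that it meets, in order, with consecutive repetitions deleted.

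**Theorem A.** *Let $d\in\{2,3\}$ and $\nu>0$, and let $M$ be a Turing machine with binary input and output. There exist*

- *trigonometric polynomials $f,u_*,\varphi_0,\varphi_1$ and positive integers $c,C$;*
- *steady solutions $U_0,U_1,U_\#,U_\infty$ of (1), the last one asymptotically stable, and disjoint $L^2$-balls centred at them,*

*with the following property. For a word $w$, set*

$$\delta=2^{-c(|w|+1)},\qquad u_w=u_*+\delta\,(\varphi_0+[w]\varphi_1).$$

*If $\|u(0)-u_w\|_H\le\delta^2$, then the solution of (1) is global, $\|u(t)\|_H\le C$, and:*

1. *If $M$ halts on $w$ after $T$ steps with output $b_1\cdots b_r$, the itinerary is $b_1\#\cdots b_r\#\infty$. The solution lies in the last ball for $t\ge C(|w|+T+1)^2$ and converges to $U_\infty$.*
2. *If $M$ does not halt on $w$, the solution meets none of the balls.*

Taking $M$ universal gives one force that runs every program. In the opposite direction we prove the following; the precise definition is in Section 5.

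**Theorem B.** *The languages decided by (1) in polynomial time are exactly those in* P/poly. *If the viscosity and the Fourier coefficients involved are computable in polynomial time, the language is in* P.

### Sketch of the proof

As in [11], we start from the state graph of the machine. We place it in phase space, with steady states as vertices and heteroclinic orbits as edges.

The memory is a very small displacement from this graph, in directions that are neutral at every vertex. Travelling along an edge applies a linear map to the memory. At a vertex, an instability amplifies one linear function of the memory, and its sign selects the next edge. The memory shrinks geometrically, so the nonlinear errors are summable.

Only first-order information along the graph has to be exact, and we show that this amounts to finitely many equations. To solve them within (1), we construct shear flows with any prescribed finite set of neutral wavenumbers and no unstable mode. Their centre manifolds carry approximations of any family of vector fields.

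### Implications

For a fixed force, no algorithm decides from $w$ whether the solution starting at $u_w$ converges to $U_\infty$. This holds already in dimension two, where the equations are globally well posed. The computation is carried out by an open set of initial velocities, whose size does not depend on the running time. Theorem B shows that this model offers no superpolynomial speed-up, apart from advice stored in its real constants.

## 2. Turing machines as linear graphs

### 2.1. Stack machines

A stack machine has a finite control and $m$ stacks of binary symbols. Two stacks simulate a Turing tape at constant cost per step. We represent a stack $b$, written with its top first, by $s_i=[b]$; infinite stacks are allowed.

The number $s_i$ is $0$ for the empty stack. It lies in $[\frac14,\frac12]$ if the top symbol is $0$, and in $[\frac34,1]$ if it is $1$. So the top is read from the signs of $s_i-\frac18$ and $s_i-\frac58$. Pushing a symbol $b$ is the map $s_i\mapsto(s_i+2b+1)/4$, and popping it is the inverse map.

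### 2.2. The state graph

The machine is thus a finite directed graph. Each non-halting vertex $q$ carries an affine function $t_q$ on $\mathbb R^m$, equal to $1$, $s_i-\frac18$ or $s_i-\frac58$. It has outgoing edges $(q,+)$ and $(q,-)$, the second only if $t_q\ne1$. Each edge $e$ carries an affine map $a_e$, which is a push, a pop or the identity.

A run is a sequence $(q_j,s^j)$ that follows the edges $e_{j+1}=(q_j,\operatorname{sign}t_{q_j}(s^j))$, with $s^{j+1}=a_{e_{j+1}}(s^j)$. Along a run, $|t_{q_j}(s^j)|\ge\frac18$. The *depth* of a run is the largest number of initial symbols removed from one stack.

**Lemma 2.1.** *Consider a run of depth at most $k$. If $\tilde s^0=s^0+\epsilon_0$ and $\tilde s^j=a_{e_j}(\tilde s^{j-1})+\epsilon_j$, then*

$$|\tilde s^j-s^j|_\infty\le\sum_{i\le j}4^{k+i}|\epsilon_i|_\infty .$$

*Proof.* A pop multiplies the error in its coordinate by $4$, and a push divides it by $4$. Between time $i$ and any later time, the pops on one stack exceed the pushes by at most $k+i$. ∎

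We make the machine linear by writing $v=v_0(1,s)\in\mathbb R^{m+1}$ and setting

$$\ell_q(v)=v_0\,t_q(s),\qquad A_ev=2^{-10}v_0\,(1,a_e(s)).$$

The $\ell_q$ are linear forms and the $A_e$ are invertible linear maps.

## 3. Dynamical computation

### 3.1. The network

Let $n=m+4$, and write $z=(x,y,v)\in\mathbb R^2\times\mathbb R\times\mathbb R^{m+1}$. Put

$$\Lambda z=(-3x,y,0),\qquad E^s=\{y=0,v=0\},\qquad E^u=\{x=0,v=0\}.$$

We define a smooth vector field $X$ on $\mathbb R^n$. Choose disjoint closed balls of radius $5$, one for each vertex. In centred coordinates, let $X=\Lambda z$ on the ball of a non-halting vertex and $X=-z$ on that of a halting vertex.

For an edge $e=(q,\pm)$ with target $q'$, join the ray $E^u\cap\{\pm y>0\}$ of $q$ to a ray in the plane $E^s$ of $q'$. Use distinct incoming rays and disjoint arcs outside the balls, and extend $X$ so that these curves are orbits.

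If $q'$ is non-halting, the flow gives a transition map $T_e$ from the section $\{y=\pm1\}$ of $q$, with coordinates $(x,v)$, to the section $\{|x|=1\}$ of $q'$. By changing $X$ in a flow box, we can give $DT_e(0)$ any invertible value with the correct orientation. We arrange that

$$\text{the }(y,v)\text{-components of }DT_e(0)(0,v)\text{ are }(\ell_{q'}(A_ev),\,A_ev). \tag{2}$$

This is possible because the $x$-directions remain free. Fix a closed ball $\mathbb B$ containing the whole network in its interior.

**Definition 3.1.** A $C^3$ field $Y$, $C^1$-close to $X$ on $\mathbb B$, is *tuned* if:

- At each non-halting vertex there is a $C^3$ chart $h_q$ on $K=\{|x|,|y|,|v|\le2\}$, close to the identity, in which $Y=\Lambda z+R$ with
$$|R|\le C\big(|v|+\min(|x|,|y|)\big)^2. \tag{3}$$
- In these charts, the transition maps of $Y$ have the same 1-jets at $0$ as those of $X$.

The sinks of $X$ persist for $Y$, and still attract a neighbourhood of the edges that lead to them.

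### 3.2. Tuned fields compute

**Proposition 3.2.** *Let $Y$ be tuned, $|x_*|=1$ and $C_1>0$. There are $c,C$ such that the following holds for every run of depth at most $k$ and every $0<\delta\le2^{-c(k+1)}$. Put $v=\delta(1,s^0)$, and take an orbit of $Y$ starting within $C_1\delta^2$ of $(x_*,\ell_{q_0}(v),v)$ in the chart of $q_0$.*

*This orbit stays in $\mathbb B$ and follows the vertices and edges of the run. The $j$-th step takes a time between $1/C$ and $C(\log\frac1\delta+j)$, and passes within $C\delta^{3/4}$ of the equilibrium of its vertex. If the run halts, the orbit converges to the corresponding sink.*

*Proof.* We first study one passage. Suppose that at time $0$ the orbit is at $(x,y,v)$ in a chart, with $|x|\le\frac32$, and with $|y|$ and $|v|$ comparable to a small number $\epsilon$. Consider the times for which $|y(t)|\le1$ and

$$|x(t)|\le2e^{-3t}+\epsilon,\qquad |y(t)|\le2|y|e^t,\qquad |v(t)|\le2|v|.$$

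For these times $\min(|x(t)|,|y(t)|)\le C\epsilon^{3/4}$, so $|R|\le C\epsilon^{3/2}$ by (3). Duhamel's formula gives

$$|x(t)-e^{-3t}x|+|e^{-t}y(t)-y|\le C\epsilon^{3/2},\qquad |v(t)-v|\le Ct\epsilon^{3/2}.$$

These estimates improve the assumed bounds for $t\le2\log\frac1\epsilon$. Hence the orbit reaches the section $\{y=\operatorname{sign}y\}$ at time $\log\frac1\epsilon+O(1)$. There $|x(t)|+|v(t)-v|\le C\epsilon^{3/2}\log\frac1\epsilon$. At time $\frac14\log\frac1\epsilon$ it is within $C\epsilon^{3/4}$ of the origin.

Let $e$ be the edge selected by the sign of $y$, and suppose that its target $q'$ is non-halting. By (2) and Taylor's formula, the orbit enters the next chart at a point $(x',y',v')$ with $|x'|=1$ and

$$|v'-A_ev|+|y'-\ell_{q'}(v')|\le C\epsilon^{3/2}\log\tfrac1\epsilon. \tag{4}$$

We now argue by induction. Assume that the orbit enters the chart of $q_j$ with $v=\delta_j(1,\tilde s^j)$, where

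$$0<\delta_j\le2^{1-9j}\delta,\qquad |\tilde s^j-s^j|_\infty\le\tfrac1{16},\qquad |y-\ell_{q_j}(v)|\le\delta_j^{4/3}.$$

This holds for $j=0$, with $\tilde s^0-s^0=O(\delta)$. It implies that $y$ has the sign of $t_{q_j}(s^j)$ and is comparable to $\delta_j$. So the orbit takes the correct edge, and (4) gives

$$2^{-11}\le\delta_{j+1}/\delta_j\le2^{-9},\qquad \tilde s^{j+1}=a_{e_{j+1}}(\tilde s^j)+O(\delta^{1/3}8^{-j}).$$

By Lemma 2.1, $|\tilde s^{j+1}-s^{j+1}|_\infty\le C4^k\delta^{1/3}$, which is at most $\frac1{16}$ if $c$ is large. The remaining induction hypothesis follows from (4). The time bound follows from $\delta_j\ge2^{-1-11j}\delta$. ∎

### 3.3. Tuning takes finitely many parameters

The next lemma adapts the first step of Sternberg's linearization argument [20].

**Lemma 3.3.** *There is an integer $N$ with the following property. Let $R$ be small in $C^N$, be supported in $\{|z|\le5\}$, and have zero $(N-1)$-jet at $0$. Then there is a $C^3$ chart $h$ on $K$ in which $\Lambda z+R$ takes the form required in (3). It depends continuously on $R$ and is the identity for $R=0$.*

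*Proof.* Let $\Phi_t$ be the flow of $\Lambda z+R$, and let $\Omega_t=\Phi_{-t}\circ e^{t\Lambda}$. Then

$$\partial_t\Omega_t(z)=-D\Phi_{-t}(e^{t\Lambda}z)\,R(e^{t\Lambda}z).$$

If $\|R\|_{C^6}\le1$, the derivatives of $\Phi_{\pm t}$ of orders $1$ to $5$ grow at an exponential rate independent of $N$. Also $|D^jR(z)|\le C\|R\|_{C^N}|z|^{N-j}$. So at $z\in E^s\cap K$, the derivatives of $\partial_t\Omega_t$ of order at most $4$ are bounded by

$$C\|R\|_{C^N}\,e^{(C_0-N)t}|z|^{N-4}\qquad(t\ge0),$$

with $C_0$ independent of $N$. Take $N>C_0+6$.

As $t\to+\infty$, the restrictions of $\Omega_t-\mathrm{id}$ and $D\Omega_t-I$ to $E^s\cap K$ converge in $C^3$ to functions $\eta^s(x)$ and $\Theta^s(x)$. These are $O(|x|^2)$ and depend continuously on $R$. Letting $t\to-\infty$ on $E^u$ gives $\eta^u(y)$ and $\Theta^u(y)$ in the same way. Define

$$h(z)=z+\eta^s(x)+\Theta^s(x)(0,y,v)+\eta^u(y)+\Theta^u(y)(x,0,v).$$

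Along $E^s$ and $E^u$, the 1-jet of $h$ is the corresponding limit of the 1-jet of $\Omega_t$.

Since $\Phi_s\circ\Omega_{t+s}=\Omega_t\circ e^{s\Lambda}$, the maps $\Phi_s\circ h$ and $h\circ e^{s\Lambda}$ have the same 1-jets along both subspaces. Differentiating in $s$, the $C^2$ field $h^*(\Lambda z+R)-\Lambda z$ vanishes there together with its first derivative. This gives (3). ∎

**Proposition 3.4.** *There are a smooth family $X_\mu=X+\sum\mu_iX_i$, with $\mu$ in a finite-dimensional closed ball, and an $\epsilon>0$ with the following property. Every continuous family $Y_\mu$ with $\|Y_\mu-X_\mu\|_{C^N(\mathbb B)}\le\epsilon$ contains a tuned field.*

*Proof.* For each non-halting vertex choose a cutoff $\chi_q$, supported in its ball and equal to $1$ on $\{|z|\le4\}$. For $Y$ near $X$, let $J_q$ be the Taylor polynomial of degree $N-1$ of $Y-X$ at the centre. Put $Y^\circ=Y-\sum\chi_qJ_q$.

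Lemma 3.3, applied to $\chi_q(Y^\circ-X)$, gives charts $h_q$. Let $\mathcal E_e$ be the difference between the 1-jet of the transition map of $Y^\circ$ in these charts and that of $X$. The map

$$\mathcal D(Y)=\big((J_q)_q,(\mathcal E_e)_e\big)$$

is continuous in the $C^N$ topology and has values in a finite-dimensional space. If $\mathcal D(Y)=0$, then $Y=Y^\circ$ is tuned.

We use two kinds of fields $X_i$. The first are $\chi_q$ times polynomial fields of degree less than $N$. The second are supported in a flow box on each edge, outside the balls. In coordinates $(s,\xi)$ with $X=\partial_s$, they equal $\beta(s)(a+A\xi)\cdot\partial_\xi$ near the edge, where $\beta$ is a bump function of integral $1$.

For $X_\mu$, the polynomials $J_q$ are the parameters of the first kind, and the charts are the identity. The parameters of the second kind insert the time-one map of $a+A\xi$ into the transition map. So $\mu\mapsto\mathcal D(X_\mu)$ is a local diffeomorphism that fixes $0$. On a small ball, every uniformly close continuous map has a zero, by Brouwer degree. ∎

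## 4. Proof of the main theorem

By scaling we take $\nu=1$. Coordinates on the torus are $(x,y)$ or $(x,y,x_3)$. A field is *planar* if it has no third component and does not depend on $x_3$. Let $B(u,v)$ be the Leray projection of $u\cdot\nabla v$, and let

$$L_U=\Delta-B(U,\cdot)-B(\cdot,U).$$

### 4.1. Shear flows with prescribed neutral modes

Let $U=(g(y),0,0)$, and consider perturbations proportional to $e^{i(px+kx_3)}$. Put $\kappa^2=p^2+k^2$ and $D=d/dy$; when $d=2$, only $k=0$ occurs. The modes with $\kappa=0$ decay.

For $\kappa\ne0$, the second component $\phi$ of an eigenfunction solves the Orr–Sommerfeld equation. If $\phi=0$, the remaining component solves an advection–diffusion equation and the eigenvalue has negative real part. For $k=0$ the two equations decouple. So the spectrum in $\operatorname{Re}\lambda\ge0$ is determined by the case $\rho=\tau=0$ of

$$(\lambda+ipg)(\kappa^2-D^2)\phi+ipg''\phi+(\kappa^2-D^2)^2\phi-\rho p^2(7D^2+\kappa^2)\phi+3ip^3(\tau\phi)'=0. \tag{5}$$

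The extra terms will describe rapid oscillations of the profile. The term with $\rho$ is the eddy viscosity of Kolmogorov flow, which is negative in some directions [14, 7].

A *profile* is a triple $(g,\rho,\tau)$ with $g$ odd, $\tau$ even, both smooth and periodic, and $\rho\in[0,1)$ constant. Its eigenvalues are the $\lambda$ for which (5) has a nonzero periodic solution. For each $(p,k)$ they are symmetric under conjugation, via $\phi(y)\mapsto\overline{\phi(-y)}$.

Fix a finite set $S$ of positive integers. A smooth family of profiles, with parameter $\vartheta\in\mathbb R^S$, is *critical* at $\vartheta^0$ if:

- at $\vartheta^0$, the only eigenvalues with $\operatorname{Re}\lambda\ge0$ are simple zero eigenvalues for $k=0$ and $p\in\pm S$;
- their continuations, which are real by symmetry, define a map $\vartheta\mapsto(\lambda_p)_{p\in S}$ with invertible derivative at $\vartheta^0$.

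**Lemma 4.1.** *For all small $\eta>0$ there is a critical family of trigonometric polynomial profiles with $\rho=1-\eta$ and $\tau^2\le\eta/4$.*

*Proof.* Put $\epsilon=\sqrt\eta$, $g=\epsilon s'$ and $\tau=\epsilon t$, where $s=\sum s_l\cos ly$, $t=\sum t_l\cos ly$, $l\ge1$, and $|t|\le\frac12$.

Suppose $\operatorname{Re}\lambda\ge0$. Multiplying (5) by $\bar\phi$ and taking the real part of the integral gives

$$2\kappa^2\|\phi'\|^2+\kappa^2(k^2+\epsilon^2p^2)\|\phi\|^2\le\epsilon|p|\big(\|s''\|_\infty+\tfrac32p^2\big)\|\phi\|\|\phi'\|.$$

The left side is at least $2\sqrt2\,\kappa^2\epsilon|p|\|\phi\|\|\phi'\|$. So $\phi=0$ when $\kappa^2\ge\|s''\|_\infty$, whatever $\epsilon>0$ is.

For the finitely many remaining $(p,k)$ we use analytic perturbation theory. At $\epsilon=0$ the eigenvalues are

$$-\frac{l^4+(2\kappa^2+7p^2)l^2+\kappa^2k^2}{\kappa^2+l^2},\qquad l\in\mathbb Z.$$

They are negative, except for a simple zero when $k=l=0$. For that eigenvalue, write $\phi=1+\epsilon\phi_1+\cdots$. The terms of order $\epsilon$ in (5) give no change in $\lambda$, and

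$$\phi_1=i\sum_l\frac{p\,[(p^2-l^2)s_l+3p^2t_l]}{l(l^2+9p^2)}\sin ly.$$

The mean of the terms of order $\epsilon^2$ gives $p^2\lambda_2+p^4+ip^3\langle s'\phi_1\rangle=0$, where $\lambda=\epsilon^2\lambda_2+O(\epsilon^3)$. Thus $\lambda_2=p^2\mathfrak m(p)$, with

$$\mathfrak m(p)=w_0-\sum_l\frac{w_l\,p^2}{l^2+9p^2},\qquad w_0=-1+\tfrac12\sum_ls_l^2,\qquad w_l=5s_l^2+\tfrac32s_lt_l.$$

We use the frequencies $l=1,\dots,2|S|$, with $s_l=\sigma$ small, and one large frequency $l_*$, with $t_{l_*}=0$. By partial fractions, we can choose $w_0,\dots,w_{2|S|}$, all of size $O(\sigma^2)$, so that

$$\mathfrak m(p)=\sigma^2\,\frac{-\prod_{r\in S}(p^2-r^2)^2+\sum_{r\in S}\vartheta_r\Pi_r(p^2)}{\prod_{l=1}^{2|S|}(l^2+9p^2)}-\frac{5s_{l_*}^2p^2}{l_*^2+9p^2}.$$

Here $|\vartheta|\le1$, and the $\Pi_r$ are the Lagrange polynomials for the nodes $r^2$. These values of $w_l$ are attained with $t_l=O(\sigma)$ and $s_{l_*}^2=2+O(\sigma^2)$. Fix $\sigma$ so that $|t|\le\frac12$.

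For large $l_*$, the equations $\mathfrak m(r)=0$, $r\in S$, have a nondegenerate solution $\vartheta=O(l_*^{-2})$. At this solution, $\mathfrak m(p)<0$ for every other positive integer $p$. Fix $l_*$ and apply the implicit function theorem to $(\lambda_r/\epsilon^2)_{r\in S}$. ∎

The next lemma trades $\rho$ and $\tau$ for actual oscillations.

**Lemma 4.2.** *For each $\eta\in(0,1]$ there is $\epsilon(\eta)\in(0,1]$ with the following property. Let $(g,\rho,\tau)$ be a family that is critical at $\vartheta^0$. Let $0\le\tilde\rho\le1-\eta$, and let $\tilde\tau$ be a smooth even family with $\tilde\tau^2\le\eta/4$. Let $G_j$ be smooth even families with $|G_j|\le\epsilon(\eta)$ and*

$$G_j\rightharpoonup0,\qquad G_j^2\rightharpoonup\rho-\tilde\rho,\qquad G_j^3\rightharpoonup\tau-\tilde\tau$$

*weakly-$*$ in $L^\infty$, uniformly in $\vartheta$ and together with first $\vartheta$-derivatives. Then for large $j$ the family $(g+G_j',\tilde\rho,\tilde\tau)$ is critical at some $\vartheta^j$, and $\vartheta^j\to\vartheta^0$.*

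*Proof.* For $G=G_j$ put $\lambda_g=\lambda+ipg$ and

$$\Theta=ipG,\qquad\Theta_2=-p^2(G^2+\tilde\rho),\qquad\Theta_3=-ip^3(G^3+3\tilde\rho G+\tilde\tau).$$

Equation (5) for the new profile is equivalent to the system

$$\begin{aligned}
\phi'&=a-\Theta\phi,\\
a'&=b+3\Theta a-2\Theta_2\phi,\\
b'&=c-2\Theta b+(2\kappa^2+\lambda_g-5\Theta_2)a+\big(3\Theta_3-(3\kappa^2+\lambda_g)\Theta-\lambda_g'\big)\phi,\\
c'&=\kappa^2\Theta a-\kappa^2(\Theta_2+\kappa^2+\lambda_g)\phi.
\end{aligned}\tag{6}$$

To check this, put $\beta=b+2\Theta a-\Theta^2\phi$. The first three equations give

$$\begin{aligned}
\beta&=\phi''+\Theta'\phi-2p^2\tilde\rho\,\phi,\\
\beta'&=c+(2\Theta'+2\kappa^2+\lambda_g+5p^2\tilde\rho)\phi'-(\lambda_g'+\kappa^2\Theta+3ip^3\tilde\tau)\phi .
\end{aligned}\tag{7}$$

Differentiating once more turns the fourth equation into (5). The point of (6) is that it contains no derivative of $G$.

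We first show that eigenvalues with $\operatorname{Re}\lambda\ge0$ have $\kappa+|\lambda|$ bounded independently of $j$. Rescale $y$ by $\kappa$, and divide $a,b,c$ by $\kappa,\kappa^2,\kappa^3$. This replaces $(p,\kappa,\lambda,g,g')$ by $(p/\kappa,1,\hat\lambda,g/\kappa,g'/\kappa^2)$, where $\hat\lambda=\lambda/\kappa^2$. Norms below are supremum norms. We use that a matrix without imaginary eigenvalues has an exponentially decaying Green function on $\mathbb R$, uniformly on compact sets of such matrices.

*Large $\hat\lambda$.* Let $r=|\hat\lambda|^{1/2}$, $w=-c/\hat\lambda$ and $\mathsf n=\|\phi\|+\|w\|$. Then

$$(a,b/r)'=r\big(b/r,\ (\hat\lambda/r^2)a\big)+O\big(r\mathsf n+|a|+|b|/r\big).$$

The leading matrix has eigenvalues $\pm\sqrt{\hat\lambda}$, whose real parts have modulus at least $r/\sqrt2$. Hence $\|a\|+\|b\|/r\le C\mathsf n$ for large $r$. Now $\tilde\phi=\phi-b/\hat\lambda$ satisfies

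$$\tilde\phi-\phi=O(\mathsf n/r),\qquad(\tilde\phi,w)'=(w,\tilde\phi)+O(\mathsf n/r).$$

So $\mathsf n\le C\mathsf n/r$, and the solution vanishes for large $r$. Thus $|\hat\lambda|\le C_0$. The constant $C_0$ is absolute when $\kappa\ge\|g\|_{C^1}$, and otherwise depends only on $\|g\|_{C^1}$.

*Large $\kappa$.* Set $G=g=0$ in the rescaled system and freeze $\tilde\tau$ at a point. The resulting matrix has no eigenvalue $il$ with $l$ real, because the real part of the symbol of (5) is at least

$$\eta+2l^2-3|\tilde\tau||l|>0.$$

For $|\hat\lambda|\le C_0$, these matrices lie in a compact set that depends only on $\eta$. Freeze at a point where the norm of a periodic solution is largest. The Green function bounds this maximum by itself times

$$C(\eta)\Big(\|G\|+\frac{\|g\|_{C^1}+\|\tilde\tau\|_{C^1}}{\kappa}\Big).$$

Choose $\epsilon(\eta)\le1/(2C(\eta))$. Then the solution vanishes for large $\kappa$.

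It remains to consider finitely many $(p,k)$ and a compact set of $\lambda$. The coefficients of (6) converge weakly to those of the system for $(g,\rho,\tau)$ with $G=0$. By Arzelà–Ascoli and uniqueness for linear equations, the fundamental matrices and their $\vartheta$-derivatives converge uniformly.

The eigenvalues, with algebraic multiplicity, are the zeros of the entire function $\det(\text{monodromy}-I)$; see [10]. Hurwitz's theorem and the inverse function theorem finish the proof. ∎

For a real number $\gamma$ and a nonzero integer $r$, let $\sigma_r=\sqrt{r^2+ir\gamma}$, with positive real part.

**Proposition 4.3.** *There is a smooth shear flow $U$ such that the spectrum of $L_U$ in $\operatorname{Re}\lambda\ge0$ consists of one simple zero eigenvalue for each wavenumber $(p,0)$, $p\in\pm S$. Moreover, $g$ equals a transcendental constant $\gamma$ on some interval $I$.*

*Let $\phi_p$ and $\psi_p$ be the null functions of the Orr–Sommerfeld operator and of its transpose. On $I$, both are linear combinations of $e^{\pm py}$ and $e^{\pm\sigma_py}$, with nonzero coefficient of $e^{\sigma_py}$.*

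*Proof.* Put $\rho_0=\epsilon(1)^2/4$, and start from Lemma 4.1 with $\eta$ small. Apply Lemma 4.2 finitely many times with $G_j=\epsilon'\cos jy$, where $\epsilon'\le\epsilon(\eta)$. Each application lowers $\rho$ by $\epsilon'^2/2$ and preserves $\tau$, so we can reach $\rho=\rho_0$.

Since $\tau$ is small, there are even analytic functions $\alpha,\beta$ with $\alpha^2+\beta^2=2\rho_0$ and $\frac34\alpha^2\beta=\tau$. One more application, with $\eta=1$ and $G_j=\alpha\cos jy+\beta\cos2jy$, gives a critical family with $\rho=\tau=0$ and $g$ analytic.

For this profile, choose $y_0\in(0,\pi)$ at which none of the functions $(D^2-p^2)\phi_p$ and $(D^2-p^2)\psi_p$ vanishes. This is possible because they are analytic and nonzero. Given $\gamma$, apply Lemma 4.2 once more with

$$G_j(y)=\chi\big(j(y-y_0)\big)\int_{y_0}^y(\gamma-g),$$

extended evenly, where $\chi$ is a bump function equal to $1$ near $0$. Then $G_j\to0$ uniformly, and the new profile equals $\gamma$ near $y_0$.

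The suitably normalized periodic solutions of (6) at $\lambda=0$ converge to those of the old profile. So do the periodic solutions $Z$ of the adjoint system, whose last component is $\psi_p$. They satisfy $\psi_p'=-Z_3$ and $\psi_p''=Z_2-2\Theta Z_3$. At $y_0$ we have

$$\Theta=0,\qquad\Theta'=ip(\gamma-g(y_0)),\qquad\Theta''=-ipg'(y_0).$$

Let $\omega$ be $(D^2-p^2)\phi_p$ or $(D^2-p^2)\psi_p$ for the new profile. By these identities and (7), $\omega(y_0)$ and $\omega'(y_0)$ converge to affine functions of $\gamma$. The first is nonzero at $\gamma=g(y_0)$.

Hence the limit of $(p^2+ip\gamma)\,\omega(y_0)^2-\omega'(y_0)^2$ is a nonzero polynomial in $\gamma$, since its first term has odd degree and its second is a square. Choose $\gamma$ transcendental and outside the zeros of these polynomials, and then take $j$ large. Near $y_0$ we have $\omega''=\sigma_p^2\omega$, and both exponentials $e^{\pm\sigma_py}$ occur in $\omega$. ∎

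### 4.2. Controlling the linear and quadratic terms

**Proposition 4.4.** *For every $n$ there is a smooth planar field $U$ such that $0$ is a semisimple eigenvalue of $L_U$ and the rest of the spectrum has negative real part. The eigenspace $E$, its spectral projection $\mathsf P$ and the map $Q(\zeta)=-\mathsf PB(\zeta,\zeta)$ satisfy:*

(a) *Every endomorphism of $E$ equals $M_h=-\mathsf P\big(B(h,\cdot)+B(\cdot,h)\big)$ for some smooth planar $h$.*

(b) *There are a linear injection $e:\mathbb R^n\to E$ and linear forms $\ell_j$ with $\ell_j\circ e=0$, such that the $\ell_j\circ Q\circ e$ span all quadratic forms on $\mathbb R^n$.*

*Proof.* Let $J=n(n+1)/2$, and let $S$ consist of $p_j=10^j$ and $q_j=10^{J+j}$ for $1\le j\le J$. Start with the shear flow of Proposition 4.3. All perturbations will be planar, so the spectral subspace near $0$ stays planar and we may use stream functions.

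Write $\{A,C\}=A_yC_x-A_xC_y$ and $\langle A,C\rangle=\int AC$, and put

$$\mathcal B(A,C)=\{A,\Delta C\}+\{C,\Delta A\}.$$

If $\Psi_0$ is the stream function of $U$, a perturbation $\Psi$ satisfies

$$\partial_t\Delta\Psi=\mathcal L\Psi-\tfrac12\mathcal B(\Psi,\Psi),\qquad\mathcal L=\Delta^2-\mathcal B(\Psi_0,\cdot).$$

The null functions of $\mathcal L$ and $\mathcal L^t$ are $\Phi_p=e^{ipx}\phi_p$ and $W_p=e^{-ipx}\psi_p$, for $p\in\pm S$. Normalize them by $\langle W_p,\Delta\Phi_p\rangle=1$. Integration by parts gives

$$\langle W,\mathcal B(\Phi,h)\rangle=\langle\mathcal T(\Phi,W),h\rangle,\qquad\mathcal T(\Phi,W)=\{\Delta\Phi,W\}+\Delta\{W,\Phi\}.$$

On exponentials $e_a=e^{a_1x+a_2y}$,

$$\mathcal T(e_a,e_b)=(a_1b_2-a_2b_1)\;b\cdot(b+2a)\;e_{a+b}. \tag{8}$$

Since $\gamma$ is transcendental, the numbers $\sigma_r^2$ are pairwise non-proportional linear polynomials in $\gamma$. Therefore the products of distinct $\sigma_r$, including the empty product, are linearly independent over $\mathbb Q(i,\gamma)$.

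For $a=(ip,\sigma_p)$ and $b=(-iq,\sigma_q)$, the two factors in (8) are

$$i(p\sigma_q+q\sigma_p)\qquad\text{and}\qquad iq\gamma+2pq+2\sigma_p\sigma_q.$$

Both are nonzero, also when $p=q$.

*Linear terms.* The entries of $M_h$ are $-\langle\mathcal T(\Phi_p,W_q),h\rangle$. On the strip $y\in I$, the function $\mathcal T(\Phi_p,W_q)$ contains the exponential $e^{i(p-q)x+(\sigma_p+\sigma_q)y}$ with nonzero coefficient. No other pair produces it: the exponent of $y$ determines $\{p,q\}$, and that of $x$ determines the order. So these functions are linearly independent, which proves (a) for the shear flow.

*Quadratic terms.* For the shear flow $Q=0$, because no element of $\pm S$ is a sum of two elements of $\pm S$. For nearby planar fields $U'$, identify the spectral subspace near $0$ smoothly with $E$. This defines a matrix $M(U')$ and a quadratic map $Q(U')$, and the derivative of $M$ at $U$ is $h\mapsto M_h$.

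Fix $p=p_j$ and $q=q_j$, and let $h$ have wavenumber $q-2p$ in $x$. This is not a difference of elements of $\pm S$, so $M_h=0$. The coefficient of $\zeta_p^2$ in the $q$-component of $Q$ is $-\frac12\langle W_q,\mathcal B(\Phi_p,\Phi_p)\rangle$. The variations of the null functions solve $\mathcal L\dot\Phi_p=\mathcal B(h,\Phi_p)$ and $\mathcal L^t\dot W_q=\mathcal T(h,W_q)$. So the derivative of this coefficient is $-\langle\mathcal N,h\rangle$, where

$$\mathcal N=\tfrac12\mathcal T(\Xi,W_q)+\mathcal T(\Phi_p,Z),\qquad\mathcal L\Xi=\mathcal B(\Phi_p,\Phi_p),\qquad\mathcal L^tZ=\mathcal T(\Phi_p,W_q).$$

The last two equations are solvable since $2p$ and $q-p$ are not in $\pm S\cup\{0\}$.

We claim that $\mathcal N\ne0$. On the strip all these functions are exponential polynomials. The homogeneous $y$-exponents are $\pm2p,\pm\sigma_{2p}$ for $\Xi$, and $\pm(q-p),\pm\sigma_{q-p}$ for $Z$. Consider the exponent $2\sigma_p+\sigma_q$ in $\mathcal N$.

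The first term of $\mathcal N$ could produce it only from an exponent $2\sigma_p$ in $\Xi$. That exponent is absent because $\mathcal B(e_a,e_a)=0$. The second term produces it only from $e_a$ in $\Phi_p$ and $e_{a+b}$ in $Z$. The latter occurs with nonzero coefficient, by (8). Applying (8) again gives the further factor

$$i(p\sigma_q+q\sigma_p)\,\big(3ip\gamma+iq\gamma+4pq+4\sigma_p\sigma_q\big)\ne0.$$

This proves the claim.

Choose $h_j$ of wavenumber $q_j-2p_j$ so that the derivative above equals $1$, and let $h=\sum(h_j+\bar h_j)$. Choose linear forms $\xi_1,\dots,\xi_J$ on $\mathbb R^n$ whose squares are a basis of the quadratic forms. Define $e$ by $\zeta_{\pm p_j}=\xi_j$ and $\zeta_{\pm q_j}=0$, and let $\ell_j=\operatorname{Re}\zeta_{q_j}$. Conservation of the wavenumber and the choice of $S$ give

$$\ell_j\circ(DQ(U)h)\circ e=\xi_j^2 .$$

Since $M_h=0$ and (a) holds, the implicit function theorem gives smooth fields $U_\epsilon=U+\epsilon h+O(\epsilon^2)$ with $M(U_\epsilon)=0$. Then $Q(U_\epsilon)/\epsilon\to DQ(U)h$. So (b) holds for small $\epsilon\ne0$. Property (a) and the stability of the remaining spectrum persist. ∎

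### 4.3. Attracting invariant manifolds

**Definition 4.5.** An evolution equation *carries* a $C^r$ field $Y$ on a closed ball $\mathbb B$ if there are a $C^r$ embedding $\iota$ of $\mathbb B$ in its phase space, a $C^r$ map $\pi$ defined near $\iota(\mathbb B)$ with $\pi\circ\iota=\mathrm{id}$, and constants $\beta,c,C>0$ with the following property. If $u(0)$ is near $\iota(\mathbb B)$ and $z(t)$ is the $Y$-orbit of $\pi(u(0))$, then $u$ exists and satisfies

$$\|u(t)-\iota(z(\beta t))\|\le Ce^{-ct}\|u(0)-\iota(z(0))\| \tag{9}$$

for as long as $z(\beta t)$ stays in $\mathbb B$.

This relation is transitive, provided the image of the inner ball lies in the interior of the outer one.

**Lemma 4.6.** *Let $Z\subset Z_0$ be Hilbert spaces, and let $A$ generate an analytic semigroup with $\|e^{tA}\|_{Z\to Z}\le Ce^{-ct}$ and $\|e^{tA}\|_{Z_0\to Z}\le Ct^{-1/2}e^{-ct}$. Consider*

$$\dot z=F(z,w),\qquad\dot w=\mathsf KAw+G(z,w),$$

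*where $(F,G)$ is bounded in $C^{r+3}$ from a neighbourhood of $\mathbb B\times\{0\}\subset\mathbb R^n\times Z$ to $\mathbb R^n\times Z_0$. For large $\mathsf K$, this system carries a field within $O(1/\mathsf K)$ of $F(\cdot,0)$ in $C^r(\mathbb B)$. The estimates depend only on the stated bounds, and the field depends continuously on $(F,G)$.*

*Proof.* Cut off $F$ and $G$ outside a smaller neighbourhood. The invariant manifold theorem [12, §6.1] gives, for large $\mathsf K$, an invariant graph $w=\Gamma(z)$. It is the fixed point of the Lyapunov–Perron contraction, and $\|\Gamma\|_{C^{r+2}}=O(1/\mathsf K)$ because $\int_0^\infty\|e^{\mathsf KtA}\|_{Z_0\to Z}\,dt=O(1/\mathsf K)$. Continuity in the data follows from the contraction and interpolation. Let $Y=F(z,\Gamma(z))$, with flow $\Phi_t$, and let $\iota(z)=(z,\Gamma(z))$.

The variable $\tilde w=w-\Gamma(z)$ satisfies $\dot{\tilde w}=\mathsf KA\tilde w+\tilde G(z,\tilde w)$, where $\tilde G(z,0)=0$ and $\tilde G$ has bounded derivatives. By Gronwall's inequality, $\|\tilde w(t)\|\le Ce^{-c\mathsf Kt/2}\|\tilde w(0)\|$.

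Differentiate with respect to the initial data, up to order $r$. Inductively, the derivatives of $z(t)$ are $O(e^{Ct})$ and those of $\tilde w(t)$ are $O(e^{(C-c\mathsf K/2)t})$, with $C$ independent of $\mathsf K$. So

$$\pi=\lim_{t\to\infty}\Phi_{-t}(z(t))=z(0)+\int_0^\infty D\Phi_{-t}(z(t))\,\big[F(z,w)-Y(z)\big](t)\,dt$$

converges in $C^r$. It maps orbits to orbits of $Y$, and $|\pi-z|\le C\|\tilde w\|$. This gives (9). The orbits considered there never meet the cutoff. ∎

Call a continuous family $X_\mu$ of smooth fields on $\mathbb R^n$, with $\mu$ in a compact set, *realizable* if the following holds. For all $\mathbb B$, $r\ge2$ and $\epsilon>0$, there are trigonometric polynomials $f_\mu$ such that (1) carries fields $Y_\mu$, continuous in $\mu$, with $\|Y_\mu-X_\mu\|_{C^r(\mathbb B)}\le\epsilon$.

**Proposition 4.7.** *Every such family is realizable.*

*Proof.* All choices below are continuous in $\mu$, which we omit. Take $U$ from Proposition 4.4.

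*Step 1: the fields $Q(\zeta)+M\zeta+b$ on $E$, for arbitrary $M$ and $b$.* Choose $h$ with $M_h=M$, and put $U'=U+\delta h$ and

$$f=-\Delta U'+B(U',U')+\delta^2b.$$

Writing $u=U'+\delta v$ and using the time variable $\delta t$, equation (1) becomes

$$\dot v=\delta^{-1}L_Uv-B(v,v)-B(h,v)-B(v,h)+b.$$

Apply Lemma 4.6 with $z=\mathsf Pv$ and $\mathsf K=1/\delta$. Here $Z$ and $Z_0$ are the stable subspaces in $H^2$ and $H^1$, and $B:H^2\times H^2\to H^1$ is bounded. Replacing $f$ by a high Fourier truncation adds an arbitrarily small constant term to the equation for $v$. So $f$ can be taken to be a trigonometric polynomial.

Lemma 4.6 and transitivity also give a reduction rule. If a finite-dimensional system $\dot z=F$, $\dot w=-\mathsf Kw+G$ is realizable for all large $\mathsf K$, then so is $F(\cdot,0)$. Indeed, the error of realization can be absorbed in $F$ and $G$.

*Step 2: quadratic fields $Q'(z)+M'z+b'$ on $\mathbb R^n$.* Fix a left inverse $\varpi_0$ of $e$. By Proposition 4.4(b), there are vectors $c_j\in\mathbb R^n$ such that $\varpi=\varpi_0+\sum c_j\ell_j$ satisfies $\varpi\circ Q\circ e=Q'$. Also $\varpi e=I$. Step 1 realizes

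$$\dot\zeta=Q(\zeta)-\mathsf K(\zeta-e\varpi\zeta)+e(M'\varpi\zeta+b').$$

In the coordinates $z=\varpi\zeta$ and $w=\zeta-e\varpi_0\zeta$, the reduction rule gives the required field.

*Step 3: polynomial fields.* A field of degree $D\ge3$ can be written as $F(z,z\otimes z)$, where $F$ has degree at most $D-1$. By induction on the degree, in all dimensions, the system

$$\dot z=F(z,\xi),\qquad\dot\xi=-\mathsf K(\xi-z\otimes z)$$

is realizable. Apply the reduction rule with $w=\xi-z\otimes z$.

Finally, polynomial families are dense in $C^r(\mathbb B)$. ∎

### 4.4. Assembling the computer

Take a stack machine whose first stack holds $w$ and whose other stacks have fixed initial contents. Realize the family of Proposition 3.4 by Proposition 4.7. For some $\mu$, equation (1) with $f=f_\mu$ carries a tuned field $Y$. Its equilibria give steady solutions $U_q$. By (9), those of the halting vertices are asymptotically stable.

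Write $(1,s^0)=v^{(0)}+[w]v^{(1)}$, where $v^{(0)}$ and $v^{(1)}$ do not depend on $w$. The map $\Pi=h_{q_0}^{-1}\circ\pi$ is a $C^2$ submersion onto an open subset of $\mathbb R^n$. Since trigonometric polynomials are dense, we can choose three of them with

$$\Pi(u_*)=(x_*,0,0),\qquad D\Pi(u_*)\varphi_i=\big(0,\ell_{q_0}(v^{(i)}),v^{(i)}\big)\quad(i=0,1),$$

and with $u_*$ as close to $\iota(\mathbb B)$ as we wish. If

$$\|u(0)-u_*-\delta(\varphi_0+[w]\varphi_1)\|_H\le\delta^2,$$

then Taylor's formula shows that $\Pi(u(0))$ satisfies the hypothesis of Proposition 3.2. Thus, for a run of depth at most $k$ and $\delta\le2^{-c(k+1)}$, the solution is global and bounded, and it shadows the run by (9).

The embedding $\iota$ is injective and continuous into $L^2$, with compact domain. Choose small $L^2$-balls about the $U_q$, then $u_*$ close enough to $\iota(\mathbb B)$, and finally $c$ large. The solution then meets the ball of $q$ during each visit of the run to $q$, and at no other time.

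*Proof of Theorem A.* Simulate $M$ with stacks that are initially empty except for $w$. When $M$ halts, run a loop that pops each output symbol, visits a vertex labelled by that symbol, and then visits a vertex labelled $\#$. End at a halting vertex labelled $\infty$.

Every run has depth at most $|w|$. A halting run has $T'=O(|w|+T+1)$ steps. By Proposition 3.2 it takes time at most

$$C\sum_{j\le T'}\Big(\log\frac1\delta+j\Big)=O\big((|w|+T+1)^2\big).$$

A non-halting run never visits the four labelled vertices. ∎

## 5. Computational power

**Definition 5.1.** A language $L$ is *decided by (1) in polynomial time* if there are trigonometric polynomials $f,u_*,\varphi_0,\varphi_1$, two disjoint closed $L^2$-balls, and polynomials $P_1,P_2$ with coefficients in $\mathbb N$, such that the following holds. The solutions with initial data

$$u_*+2^{-P_1(|w|)}(\varphi_0+[w]\varphi_1)$$

are global and uniformly bounded in $H^1$. At time $P_2(|w|)$ they lie in the first ball if $w\in L$, and in the second ball otherwise.

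Recall that P/poly is the class decided in polynomial time with an advice string of polynomial length that depends only on $|w|$.

**Lemma 5.2.** *Consider forces and initial data in a bounded set of trigonometric polynomials of fixed degree, whose solutions are uniformly bounded in $H^1$. For integers $t,j$, one can compute $u(t)$ within $2^{-j}$ in $L^2$ in time polynomial in $t+j$, using polynomially many digits of $\nu$ and of the coefficients.*

*Proof.* By the Gevrey estimate of Foias and Temam [9], a solution bounded in $H^1$ with such data and force satisfies $\sup_t\|e^{a|\nabla|}u(t)\|_{H^1}\le C$ for some $a>0$. Let $u_N$ be the Galerkin approximation with frequencies at most $N$. The $L^2$ energy estimate gives

$$\|u(t)-u_N(t)\|_{L^2}\le Ce^{Ct-aN/2}.$$

So $N=O(t+j)$ suffices.

The Galerkin system is quadratic, has dimension and coefficients polynomial in $N$, and has a bounded solution. That solution is therefore holomorphic and bounded in complex time discs of radius $1/\mathrm{poly}(N)$. A Taylor step of order $J$ over half this radius has error $\mathrm{poly}(N)\,2^{-J}$. Errors grow by at most $e^{t\,\mathrm{poly}(N)}$, so polynomial order and polynomial precision suffice. ∎

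*Proof of Theorem B.* Suppose $L$ is decided by (1) in polynomial time. Apply Lemma 5.2, with the required digits as advice, and separate the two balls by a rational linear functional. This shows $L\in\mathrm{P/poly}$. If the digits are computable in polynomial time, then $L\in\mathrm P$.

Conversely, let $L\in\mathrm{P/poly}$. Concatenate its advice strings into one infinite word and place it on an extra stack. A stack machine with two halting vertices then decides $L$ in a polynomial number $T(|w|)$ of steps. Its runs have depth at most $T(|w|)$. Section 4.4 applies with $\delta=2^{-c(T(|w|)+1)}$, and the total time is polynomial. ∎

A real constant can store noncomputable information, so one should check that the undecidability does not come from the constants. Following [18], we allow algorithms oracle access to them.

**Corollary 5.3.** *For $d=2$ and $\nu=1$, there are data $f,u_*,\varphi_0,\varphi_1,c$ and an open $L^2$-ball $\mathcal O$ such that no algorithm decides from $w$ whether the solution starting at $u_w$ lies in $\mathcal O$ at some integer time. This holds even with an oracle for the coefficients.*

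*Proof.* Apply Theorem A to a universal machine. Fix the Fourier supports, a rational box containing the coefficients, and the integers $c,C$. Fix small rational balls with $U_\infty\in\mathcal O'$ and $\overline{\mathcal O'}\subset\mathcal O$. Consider the coefficient vectors in the box that satisfy, for all words $w$ and integers $t\ge0$:

- $u(t)\in\overline{\mathcal O'}$ if $M$ halts on $w$ after $T$ steps and $t\ge C(|w|+T+1)^2$;
- $u(t)\notin\mathcal O$ if $M$ runs on $w$ for more than $Ct$ steps.

For large $C$ this set is nonempty, by Section 4.4 and the time bounds in Proposition 3.2. It is effectively closed by Lemma 5.2, since the $H^1$ bound is automatic in dimension two.

By the low basis theorem [13], a nonempty effectively closed set of signed-digit expansions has a member from which the halting problem cannot be computed. For that member, the solution lies in $\mathcal O$ at some integer time exactly when $M$ halts on $w$. ∎

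## 6. Conclusions

The state graph that underlies Topological Kleene Field Theory can be realized in the phase space of a viscous fluid, with the flat metric and a steady force. The resulting model has quadratic slowdown, and it has no superpolynomial advantage beyond advice.

The result has three limitations. The invariant manifold attracts only locally. The computation tolerates errors in the initial velocity, but the force must solve finitely many exact equations. Finally, we obtain its coefficients by a degree argument and have not proved that they can be chosen computable. It would be interesting to give an explicit force, and to replace the force by a steady motion of the walls of a container.

## References

1. P. Ashwin, C. Postlethwaite, *On designing heteroclinic networks from graphs*, Physica D 265 (2013).
2. O. Bournez, D. Graça, A. Pouly, *Polynomial time corresponds to solutions of polynomial ordinary differential equations of polynomial length*, J. ACM 64 (2017).
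3. R. Cardona, *Hydrodynamic and symbolic models of computation with advice*, Rev. Mat. Iberoam. (2024).
4. R. Cardona, E. Miranda, D. Peralta-Salas, *Turing universality of the incompressible Euler equations and a conjecture of Moore*, arXiv:2104.04356.
5. R. Cardona, E. Miranda, D. Peralta-Salas, *Computability and Beltrami fields in Euclidean space*, arXiv:2111.03559.
6. R. Cardona, E. Miranda, D. Peralta-Salas, F. Presas, *Constructing Turing complete Euler flows in dimension 3*, Proc. Natl. Acad. Sci. 118 (2021).
7. B. Dubrulle, U. Frisch, *Eddy viscosity of parity-invariant flow*, Phys. Rev. A 43 (1991).
8. S. Dyhr, Á. González-Prieto, E. Miranda, D. Peralta-Salas, *Turing complete Navier–Stokes steady states via cosymplectic geometry*, arXiv:2507.07696.
9. C. Foias, R. Temam, *Gevrey class regularity for the solutions of the Navier–Stokes equations*, J. Funct. Anal. 87 (1989).
10. R. Gardner, *On the structure of the spectra of periodic travelling waves*, J. Math. Pures Appl. 72 (1993).
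11. Á. González-Prieto, E. Miranda, D. Peralta-Salas, *Topological Kleene Field Theories as a model of computation*, arXiv:2503.16100.
12. D. Henry, *Geometric Theory of Semilinear Parabolic Equations*, Lecture Notes in Math. 840, Springer, 1981.
13. C. Jockusch, R. Soare, *$\Pi^0_1$ classes and degrees of theories*, Trans. Amer. Math. Soc. 173 (1972).
14. L. Meshalkin, Ya. Sinai, *Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid*, J. Appl. Math. Mech. 25 (1961).
15. C. Moore, *Generalized shifts: unpredictability and undecidability in dynamical systems*, Nonlinearity 4 (1991).
16. OpenAI, *A Fixed Particle Test for Computation in a Forced Viscous Flow* and *Universal Computation with Eventually Stationary Navier–Stokes Forcing*, preprints, 2026, github.com/openai/math.
17. P. Poláčik, *High-dimensional ω-limit sets and chaos in scalar parabolic equations*, J. Differential Equations 119 (1995).
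18. C. Rojas, M. Yampolsky, *The computational capacity of the Logistic family*, arXiv:2611.03028.
19. H. Siegelmann, E. Sontag, *Analog computation via neural networks*, Theoret. Comput. Sci. 131 (1994).
20. S. Sternberg, *On the structure of local homeomorphisms of Euclidean n-space, II*, Amer. J. Math. 80 (1958).
21. T. Tao, *Finite time blowup for an averaged three-dimensional Navier–Stokes equation*, J. Amer. Math. Soc. 29 (2016).
22. S. Vakulenko, *Navier–Stokes equations under Marangoni boundary conditions generate all hyperbolic dynamics*, arXiv:1511.02047.
23. S. Vakulenko, *Strange attractors for Overbeck–Boussinesq model*, arXiv:1901.01254.
24. *The Navier–Stokes equations are chaotic*, arXiv:2612.09214.
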